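# CONNECTIONS AND TENSOR FIELDS THAT LIGHT RAYS DO NOT DETECT

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** A compactly supported abelian connection on Minkowski space is determined, up to gauge, by its parallel transport along light rays. We show that in dimension $1+2$ this fails for every nonabelian compact connected group, even for arbitrarily small smooth connections. We also construct smooth Lorentzian metrics, arbitrarily close to the Minkowski metric, for which the light ray transform on tensor fields of every positive order has an infinite dimensional kernel beyond the natural one.

## 1. Introduction and the main results

Write the points of $\mathbb R^3$ as $x=(t,z)$ with $t\in\mathbb R$, $z\in\mathbb C$, and let $g_0=-dt^2+|dz|^2$. We use $\Delta$ for the open unit disc, $D$ for the open Euclidean unit ball of $\mathbb R^3$, and $bB$ for the unit sphere of $\mathbb C^2$. Smooth means $C^\infty$. The light rays are the lines in the directions

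$$X=\partial_t+\mu\,\partial_z+\mu^{-1}\partial_{\bar z},\qquad \mu\in b\Delta .$$

Let $G$ be a compact connected matrix group. A *connection* is a smooth 1-form $A$ with values in its Lie algebra. If $A$ has compact support and $\gamma$ is a light ray, put $S_A(\gamma)=Y(+\infty)$, where

$$\dot Y+A(\dot\gamma)Y=0,\qquad Y(-\infty)=I .$$

The map $S_A$ is the *nonabelian light ray transform* of $A$. It is unchanged by a gauge transformation $A\mapsto hAh^{-1}-(dh)h^{-1}$ in which $h\colon\mathbb R^3\to G$ equals $I$ outside a compact set.

**QUESTION 1.1** *Let $A,A'$ be compactly supported connections with $S_A=S_{A'}$. Are they related by such a gauge transformation?*

For abelian $G$ the answer is yes. The Fourier transform of $d(A-A')$ is entire and vanishes at spacelike covectors, so it vanishes identically. For nonabelian $G$, the time independent version of the problem leads to the nonabelian Radon transform [N, E]. The time dependent problem arises in the recovery of connections from wave equations. Chen, Lassas, Oksanen and Paternain [CLOP] get around it by using a nonlinear equation and broken light rays. As far as we know, Question 1.1 has been open for nonabelian groups in every dimension $1+n$, $n\ge2$.

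**EXAMPLE 1.1** Let $P$ be the orthogonal projection of $\mathbb C^2$ onto the line spanned by $(1,z)$, and let $u=I-P+\mu P$. By Lemma 3.1 below, $-(Xu)u^{-1}=A(X)$ for a $U(2)$ connection $A=O(|z|^{-2})$. Since $u$ has the same limit at both ends of each light ray, the parallel transport is trivial. Yet $A$ is not flat, because it is independent of $t$ and $|A(\partial_t)|$ is not constant. This is Ward's static soliton [W]; see also [N]. It cannot be localized, since $z$ can only be replaced by another meromorphic function. We shall see that localization becomes possible when the zero of $\det u$ is allowed to move with $x$.

**THEOREM 1.1** *Given $N\in\mathbb N$ and $\varepsilon>0$, there is a smooth family $A_s$, $0\le s\le1$, of $SU(2)$ connections with compact support in $D$ such that*

*(a) $\|A_s\|_{C^N}<\varepsilon$ and $S_{A_s}=S_{A_0}$ for all $s$;*

*(b) if $s\ne s'$, no smooth map $h\colon\mathbb R^3\to SU(2)$ transforms $A_{s'}$ into $A_s$.*

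*Moreover, the answer to Question 1.1 is negative for every nonabelian compact connected group.*

The same mechanism applies to the linear problem on curved space-times. For a Lorentzian metric $g$ and a symmetric tensor field $f$ of order $r$ with compact support, put

$$I_gf(\gamma)=\int f(\dot\gamma,\dots,\dot\gamma)\,ds ,$$

where $\gamma$ runs over the affinely parametrized null geodesics. Call $f$ *trivial* if $f=d^sh+g\odot k$ with $h$ compactly supported. Here $d^s$ is the symmetrized covariant derivative, and the second term is absent for $r=1$. Trivial fields integrate to zero. Call $f$ *trivial at* $q\in bD$ if such a representation holds on $V\cap\overline D$, for some neighbourhood $V$ of $q$, with $h=0$ on $V\cap bD$.

For $r=1$, the transform $I_g$ is the information about a magnetic potential that geometric optics extracts from boundary data [SY]. For $r=2$ it is the linearization of the Lorentzian scattering rigidity problem [S2]. Injectivity theorems for light ray transforms assume real analyticity [S1, JR] or a timelike symmetry [FIO, OPS]; see [LOSU] for the microlocal theory. On Riemannian 3-manifolds, in contrast, smoothness and convexity suffice for functions, for tensors of order at most two, and for connections [UV, SUV, PSUZ]. In the Lorentzian case they do not.

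**THEOREM 1.2** *Given $N\in\mathbb N$ and $\varepsilon>0$, there is a smooth Lorentzian metric $g$ on $\mathbb R^3$, equal to $g_0$ outside $D$ and satisfying $\|g-g_0\|_{C^N}<\varepsilon$, with the following property. For every $r\ge1$ there is an infinite dimensional space $\mathcal K_r$ of smooth real symmetric tensor fields of order $r$, supported in $\overline D$, such that*

*(a) $I_gf=0$ for all $f\in\mathcal K_r$;*

*(b) no nonzero $f\in\mathcal K_r$ is trivial, or trivial at any point of $bD$.*

**REMARK** For $N\ge2$ and small $\varepsilon$, the metric $g$ traps no null geodesics and has no conjugate points in $\overline D$, and $t^2+|z|^2$ is strictly convex there. Thus both global injectivity and the local support theorem fail in the most favourable geometry. Unlike in Boman's counterexample for weighted Radon transforms [Bo], there is no free weight to adjust. We do not settle the case $r=0$, or either problem in dimension four and higher; see Section 7.

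Our method shares one step with Globevnik's paper [G] on testing holomorphic extendibility. Following Tumanov [T], he continues a function from a circle to both halves of a Riemann sphere and identifies it by the Liouville theorem. His examples of finite smoothness, $z^{k+2}/\bar z$, escape this argument because their continuations have one pole on each sphere. We use a similar continuation from the circle of light directions at $x$, and allow one pole in $\Delta$, which moves with $x$. The Liouville theorem then reduces the conditions along all light rays to a single tangential Cauchy–Riemann equation on $bB$. We treat that equation through Fourier modes. The result we need is the following.

**THEOREM 1.3** *Let $\mathcal T=\{\zeta\in bB\colon|\zeta_1|^2\le1/2\}$. Let $L$ be a smooth complex vector field on a neighbourhood of $\mathcal T$ in $bB$ with $L\zeta_1=L\zeta_2=0$. Given $N$ and $\varepsilon>0$, there are smooth functions $U\not\equiv0$ and $a$, supported in $\mathcal T$, such that $LU=aU$ and $\|a\|_{C^N}<\varepsilon$.*

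Local nonuniqueness for equations of this kind is known [Al, Ro]. We need compact support, so we give a proof; its patching technique is due to Cohen [Co, H]. The matrix $u$ used in Section 3 is the simple dressing factor of [ZM, U, W], which Paternain [P] applied to transparent connections. For fibrewise holomorphic extension in the Riemannian setting see [BMP].

## 2. From Minkowski space to the sphere

The vector field $\mu X=\partial_{\bar z}+\mu\partial_t+\mu^2\partial_z$ makes sense for every $\mu\in\mathbb C$. Given a smooth function $m$ with values in $\Delta$, denote its value at $\mu=m(x)$ by

$$L=\partial_{\bar z}+m\,\partial_t+m^2\partial_z .\tag{2.1}$$

We need functions $m$ with $Lm=0$. These are the three dimensional analogues of shear-free congruences [BW]. For $R>1$ take

$$m=\frac{z}{t-iR}.$$

Then $|m|<1$ on $\overline D$, and $m\to0$ in $C^\infty(\overline D)$ as $R\to\infty$. Differentiation gives

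$$Lm=0,\qquad L\bar m=\frac{1-|m|^2}{t+iR}\ne0 .\tag{2.2}$$

**PROPOSITION 2.1** *There is a diffeomorphism $\zeta=(\zeta_1,\zeta_2)$ of $D$ onto a neighbourhood of $\mathcal T$ in $bB$ such that $L\zeta_1=L\zeta_2=0$ and $\zeta^{-1}(\mathcal T)\subset\frac12D$.*

**Proof.** Put $W=(m\bar z-t)/R$. Since $Lm=0$, $L\bar z=1$ and $Lt=m$, we have $LW=0$. Since $m\bar z=|m|^2(t+iR)$,

$$W=-\frac{t(1-|m|^2)}{R}+i|m|^2 .$$

So $x\mapsto(m,W)$ maps $\{|m|<1\}$ diffeomorphically onto the part of the quadric $\operatorname{Im}W=|m|^2$ where $|m|<1$. Its inverse is

$$t=-\frac{R\operatorname{Re}W}{1-|m|^2},\qquad z=m(t-iR).$$

For $\kappa>0$ the Cayley transform

$$\zeta_1=\frac{W-i\kappa^2}{W+i\kappa^2},\qquad \zeta_2=\frac{2\kappa m}{W+i\kappa^2}$$

maps the quadric diffeomorphically onto $bB\setminus\{(1,0)\}$, and $L\zeta_j=0$. If $|\zeta_1|^2\le1/2$ then $|m|^2\le|W|\le6\kappa^2$. Hence, for small $\kappa$, all of $\mathcal T$ is covered and its preimage lies in $\frac12D$. ∎

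From now on we identify $\mathcal T$ with its preimage. It is a smooth solid torus in $\frac12D$, so $\mathbb R^3\setminus\mathcal T$ is connected.

## 3. Reduction of Theorem 1.1 to one equation

**LEMMA 3.1** *On an open subset of $\mathbb R^3$, let $m$ be a smooth function with $|m|<1$ and $Lm=0$, where $L$ is given by (2.1). Let $C$ be a $U(2)$ connection, and let $e$ be a smooth nowhere vanishing $\mathbb C^2$-valued function with*

$$Le+C(L)e=0 .\tag{3.1}$$

*Let $P$ be the orthogonal projection onto $\mathbb Ce$, let $Q=I-P$, and put*

$$\phi=\frac{\mu-m}{1-\bar m\mu},\qquad u=Q+\phi P .$$

*Then there is a $U(2)$ connection $A$ such that, for all $\mu\in b\Delta$,*

$$A(X)=u\,C(X)\,u^{-1}-(Xu)u^{-1}.\tag{3.2}$$

**Proof.** Fix $x$, denote the right side of (3.2) by $F(\mu)$, and write $C$ for $C(X)$. For $\mu\in b\Delta$ the matrix $u$ is unitary and $X$ is real, so $F^*=-F$. Using $u^{-1}=Q+\phi^{-1}P$ we get

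$$F=QCQ+PCP+\phi PCQ-Q(XP)+(1-\phi)P(XP)+\phi^{-1}\big[Q(XP+CP)-(X\phi)P\big].$$

Here

$$X\phi=\frac{-(1-\bar m\mu)Xm+\mu(\mu-m)X\bar m}{(1-\bar m\mu)^2}.$$

Since $\mu X$ is a polynomial in $\mu$, the function $\mu F$ is holomorphic on $\overline\Delta$ except for a possible simple pole at $\mu=m$. At that point, $\mu$ times the square bracket equals

$$Q\big(LP+C(L)P\big)+\frac{Lm}{1-|m|^2}\,P .$$

The second term is zero by assumption. The first term vanishes on $\ker P$, since differentiating $P^2=P$ gives $Q(LP)Q=0$. Differentiating $Pe=e$ gives $Q(LP)e=QLe$, so by (3.1) it vanishes on $e$ as well. Thus there is no pole.

On $b\Delta$ we have $F/\mu=-(\mu F)^*$. Hence $F/\mu$ extends holomorphically to the other half of the Riemann sphere, including $\infty$. So $\mu F$ is entire and $O(|\mu|^2)$, and the Liouville theorem gives

$$F=F_{-1}\mu^{-1}+F_0+F_1\mu,\qquad F_0^*=-F_0,\quad F_{-1}=-F_1^* .$$

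The $F_j$ are Fourier coefficients of $F$, so they are smooth in $x$. Take $A=F_0\,dt+F_1\,dz+F_{-1}\,d\bar z$. ∎

We now deduce Theorem 1.1 from Theorem 1.3, which is proved in Section 6.

**The connections.** Take $m$ and $L$ from Section 2. Take $U$ and $a$ from Theorem 1.3, and regard them as functions on $\mathbb R^3$ supported in $\mathcal T$. Put

$$\alpha=-\frac{a}{L\bar m}\,d\bar m+\overline{\Big(\frac{a}{L\bar m}\Big)}\,dm,\qquad C=\begin{pmatrix}0&0\\0&\alpha\end{pmatrix},\qquad e_s=\begin{pmatrix}1\\ sU\end{pmatrix}.$$

The form $\alpha$ is purely imaginary, and $\alpha(L)=-a$ by (2.2). So every $e_s$ satisfies (3.1). Let $P_s,Q_s,u_s$ and $A_s'$ be the objects that Lemma 3.1 provides on $D$.

Since $\det u_s=\phi$, the trace of $A'_s$ does not depend on $s$. Let $A_s''$ be the trace-free part of $A'_s$. Outside $\mathcal T$, neither $u_s$ nor $A_s''$ depends on $s$.

Choose a real $\eta\in C_c^\infty(D)$ equal to $1$ on $\frac12D$. Choose an $SU(2)$ connection $E$ with compact support in $D\setminus\operatorname{supp}\eta$ whose curvature components span $\mathfrak{su}(2)$ at some point $x_0$. If $E(x_0)=0$ this is a condition on $dE(x_0)$ alone, so $E$ can be taken arbitrarily small. Define

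$$A_s=\eta A_s''+E .$$

**Proof of (a).** Put $w=u_su_{s'}^{-1}$ on $D\times b\Delta$. This function takes values in $SU(2)$ and equals $I$ for $x\notin\mathcal T$, so we may extend it by $I$ to $\mathbb R^3\times b\Delta$. We claim that

$$Xw+A_s(X)w-wA_{s'}(X)=0\quad\text{on }\mathbb R^3\times b\Delta .\tag{3.3}$$

On $\frac12D$ this follows from (3.2), because the traces cancel. Outside $\mathcal T$ it holds because $w=I$ and $A_s=A_{s'}$.

By (3.3), if $Y$ is parallel for $A_{s'}$ along a light ray, then $wY$ is parallel for $A_s$. Since $w=I$ near both ends of the ray, $S_{A_s}=S_{A_{s'}}$.

To make the connections small, note that $A_0'(X)=\operatorname{diag}(-X\phi/\phi,\ \alpha(X))$. Fix $\eta$ and a small $E$. Take $R$ so large that the first entry is small in $C^N$. With $R$ and $\zeta$ fixed, take $a$ so small that $\alpha$ is small in $C^N$. Finally, multiply $U$ by a small positive constant. This preserves $LU=aU$ and makes $A_s-A_0$ small for $0\le s\le1$.

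**Proof of (b).** Suppose that $h$ transforms $A_{s'}$ into $A_s$, that is,

$$dh+A_sh-hA_{s'}=0 .\tag{3.4}$$

The two connections agree near $x_0$, so $h(x_0)$ commutes with their curvature at $x_0$. Hence $h(x_0)=\pm I$, and we may assume that $h(x_0)=I$. On the connected set $\mathbb R^3\setminus\mathcal T$ both $h$ and $I$ solve (3.4), so $h=I$ there.

Along each light ray, $h$ and $w$ now solve the same linear differential equation and agree outside $D$. Thus $w=h$, and so $w$ is independent of $\mu$. However,

$$w=Q_sQ_{s'}+P_sP_{s'}+\phi\,P_sQ_{s'}+\phi^{-1}Q_sP_{s'} ,$$

and $Q_sP_{s'}\ne0$ wherever $U\ne0$, provided $s\ne s'$. Since $\phi$ runs through $b\Delta$ together with $\mu$, this is a contradiction.

**Other groups.** A nonabelian compact connected group $G$ admits a homomorphism $\varrho\colon SU(2)\to G$ with finite kernel. The connections $\varrho_*A_s$ satisfy (3.3) with $\varrho(w)$ in place of $w$, so they have the same transform. A gauge transformation between two of them that equals $I$ outside a compact set would coincide with $\varrho(w)$. This is impossible for $s\ne s'$, because $\varrho(w)$ still depends on $\mu$. Theorem 1.1 is now reduced to Theorem 1.3.

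## 4. Reduction of Theorem 1.2 to one equation

This time we keep the pole fixed relative to a frame and let the metric vary. We use the following form of Cohen's example, which is also proved in Section 6.

**LEMMA 4.1** *There are smooth functions $v(t,y)$ and $c(t,y)$ on $\mathbb R^2$, vanishing for $y\le0$, such that $v_y=c\,v_t$. Moreover, $v$ and $v_t$ have no zeros on the lines $y=1/k$ for all large integers $k$.*

**The metric.** For small $\delta>0$ put $y=\delta(1-t^2-|z|^2)$ and

$$\psi(t,z)=v(t,y),\qquad b(t,z)=\frac{2\delta z\,c(t,y)}{1-2\delta t\,c(t,y)} .$$

Both functions are smooth and vanish outside $D$, and $b\to0$ in $C^\infty$ as $\delta\to0$. Define

$$g=-\big(dt-\operatorname{Re}(\bar b\,dz)\big)^2+|dz|^2,\qquad Z=2\partial_z+\bar b\,\partial_t .$$

Take $\delta$ so small that $\|g-g_0\|_{C^N}<\varepsilon$ and that every null geodesic leaves $\overline D$ for good in both directions. The second condition holds for small $\delta$ by continuous dependence of geodesics on the metric.

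We have $\psi_t=(1-2\delta tc)v_t$ and $\psi_{\bar z}=-\delta zc\,v_t$. Hence $\bar Z\psi=0$. Differentiating in $t$ gives $\bar Z\psi_t+b_t\psi_t=0$. So, for every polynomial $\Pi$, the function $U=\Pi(\psi)\psi_t$ satisfies

$$\bar ZU+b_tU=0 .\tag{4.1}$$

The functions $\psi$ and $\psi_t$ have no zeros on a sequence of spheres converging to $bD$, and $\psi\to0$ along these spheres. Therefore

$$bD\subset\operatorname{supp}U\subset\overline D\qquad\text{whenever }\Pi\ne0 .\tag{4.2}$$

**The tensor fields.** For a real covector $p$ put $\tau=p(\partial_t)$ and $\pi=p(Z)$. The geodesic flow is generated by the Hamilton field $\mathcal X$ of $\frac12(\pi\bar\pi-\tau^2)$. Nonzero null covectors satisfy $\pi\bar\pi=\tau^2\ne0$. Using $g$, we identify symmetric tensors with homogeneous polynomials in $p$. Then $d^sh$ corresponds to $\mathcal Xh$.

The commutators of the frame are

$$[\partial_t,Z]=\bar b_t\partial_t,\qquad[\partial_t,\bar Z]=b_t\partial_t,\qquad[Z,\bar Z]=i\omega\,\partial_t ,$$

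with $\omega$ real. The Poisson bracket of $p(V_1)$ and $p(V_2)$ is $p([V_1,V_2])$. So on the null cone

$$2\mathcal XU=\pi\bar ZU+\bar\pi ZU-2\tau U_t,$$

$$2\mathcal X\tau=-\tau(b_t\pi+\bar b_t\bar\pi),\qquad 2\mathcal X\pi=-\pi(i\omega\tau+2\bar b_t\bar\pi).$$

The function $u=U\pi^r/\tau$ is smooth on the nonzero null covectors, and

$$2\mathcal Xu=\frac{\pi^r}{\tau}\Big[\pi(\bar ZU+b_tU)+\bar\pi\big(ZU+(1-2r)\bar b_tU\big)-\tau(2U_t+ir\omega U)\Big].\tag{4.3}$$

On the circle $\tau=1$, $\pi=\mu$, the first term in the bracket gives a pole of order $r+1$ at $\mu=\infty$. This is one order more than a tensor of order $r$ can have, and (4.1) removes it. Since $r\ge1$ and $\pi\bar\pi=\tau^2$, what remains is a polynomial. Thus $\mathcal X(\operatorname{Re}u)=f$ on the null cone, where

$$f=\tfrac12\operatorname{Re}\Big[\pi^{r-1}\tau\big(ZU+(1-2r)\bar b_tU\big)-\pi^r(2U_t+ir\omega U)\Big].$$

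This is a smooth real symmetric tensor field of order $r$, supported in $\overline D$. Let $\mathcal K_r$ be the space of these fields as $\Pi$ varies. Since $u$ vanishes outside $D$, integration along null geodesics gives $I_gf=0$. This proves (a).

**Proof of (b).** Suppose that $f$ is trivial at $q\in bD$, so that $f=d^sh+g\odot k$ near $q$ with $h=0$ on $bD$. Then $\operatorname{Re}u-h$ is constant along null geodesics in $\overline D$ near $q$, and it vanishes over $bD$.

Some null direction at $q$ is transversal to $bD$. Hence there is an arc of $b\Delta$ such that, for all $x\in D$ near $q$ and all $\mu$ in this arc, the geodesic determined by $(x,\tau=1,\pi=\mu)$ reaches $bD$ near $q$. On this arc,

$$\operatorname{Re}\big(U(x)\mu^r\big)=h(x,\tau=1,\pi=\mu).$$

The right side is a trigonometric polynomial of degree at most $r-1$, so $U(x)=0$. By (4.2), $\Pi=0$.

If instead $f$ is trivial with $h$ compactly supported, then $\operatorname{Re}u=h$ on the whole null cone. The same comparison of degrees gives $U\equiv0$, and again $\Pi=0$.

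In particular, the real linear map $\Pi\mapsto f$ is injective, so $\mathcal K_r$ is infinite dimensional. Theorem 1.2 is now reduced to Lemma 4.1.

## 5. Patching exact solutions

Both remaining statements follow from one lemma. The principle is to cut off each exact solution in a region where a neighbouring solution is much larger.

Let $y$ be a smooth real function on a manifold $M$ such that $\{0\le y\le1\}$ is compact. We measure $C^j$ norms on this set in a fixed finite atlas. The constants in $O(k)$ may depend on $j$. Put

$$E_k=\{y>0,\ |1/y-k|\le2\},\qquad J_k=\{y>0,\ |1/y-k|\le1/4\}.$$

**LEMMA 5.1** *Let $L$ be a smooth complex vector field on $M$. For all large $k$, let $h_k$ be a smooth function on $M$ with $Lh_k=0$, such that*

*(i) $0<|h_k|\le e^{-k^2}$ on $E_k$, and each $C^j$ norm of $dh_k/h_k$ on $E_k$ is at most $e^{O(k)}$;*

*(ii) $|h_{k\pm1}|\le e^{-k^2}|h_k|$ on $J_k$.*

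*Given $N$ and $\varepsilon>0$, there are smooth functions $U$ and $a$, vanishing for $y\le0$, such that $LU=aU$, $\|a\|_{C^N}<\varepsilon$, and $U$ has no zeros on $J_k$ for large $k$.*

*Suppose also that $T$ is a smooth vector field with $Ty=0$ and $Th_k=i\lambda_kh_k$, where the $\lambda_k$ are constants with $1\le|\lambda_k|\le e^{O(k)}$. Then $TU$ has no zeros on $J_k$ for large $k$, and $LU=\beta\,TU$ for a smooth function $\beta$ vanishing for $y\le0$.*

**Proof.** Choose $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-7/8,7/8]$. Let $K$ be a large integer. For $k\ge K$ put $\chi_k=\chi(1/y-k)$ where $y>0$, and $\chi_k=0$ elsewhere. Redefine $\chi_K$ to be $1$ where $y\ge1/K$. Put

$$U=\sum_{k\ge K}\chi_kh_k .$$

The derivatives of $\chi_k$ grow polynomially in $k$. By (i), the terms with $k>K$ have $C^j$ norms at most $e^{-k^2+O(k)}$. So $U$ is smooth, and it vanishes for $y\le0$.

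The function $LU=\sum(L\chi_k)h_k$ vanishes outside the sets $\{|1/y-k|\le1/8\}$, $k\ge K$. These lie in the interiors of the pairwise disjoint sets $J_k$.

On $J_k$ put $r_k^\pm=\chi_{k\pm1}h_{k\pm1}/h_k$, with $r_K^-=0$. Since $J_k\subset E_{k\pm1}$, conditions (i) and (ii) show that the $C^j$ norms of $r_k^\pm$ are at most $e^{-k^2+O(k)}$, uniformly in $K$. On $J_k$ we have

$$U=h_k(1+r_k^-+r_k^+),\qquad LU=h_k\,L(r_k^-+r_k^+).$$

So $U\ne0$ on $J_k$ once $K$ is large. The function $a_k=LU/U$ on $J_k$, extended by zero, is smooth and has $C^j$ norms at most $e^{-k^2+O(k)}$. Hence $a=\sum_{k\ge K}a_k$ is smooth, vanishes for $y\le0$, and satisfies $LU=aU$. Its $C^N$ norm tends to $0$ as $K\to\infty$.

Under the additional assumption, on $J_k$,

$$TU=ih_k\big(\lambda_k+\lambda_{k-1}r_k^-+\lambda_{k+1}r_k^+\big).$$

The factor in parentheses has modulus at least $1/2$ when $K$ is large. The preceding argument, applied to $LU/TU$, therefore gives $\beta$. ∎

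## 6. Proofs of Theorem 1.3 and Lemma 4.1

**Proof of Theorem 1.3.** Put $\sigma=|\zeta_1|^2$ and $y=1/2-\sigma$, so that $\{y\ge0\}=\mathcal T$. Let

$$\sigma_k=\frac12-\frac1k,\qquad p_k=k^7-2k^6=2k^7\sigma_k,\qquad q_k=k^7+2k^6=2k^7(1-\sigma_k),$$

and consider the Fourier modes

$$h_k=e^{-k^2}\Big(\frac{\zeta_1}{\sqrt{\sigma_k}}\Big)^{p_k}\Big(\frac{\zeta_2}{\sqrt{1-\sigma_k}}\Big)^{q_k}.$$

Clearly $Lh_k=0$. On $bB$ we have $\log|h_k|=-k^2+k^7G_k(\sigma)$, where

$$G_k(\sigma)=\sigma_k\log\frac{\sigma}{\sigma_k}+(1-\sigma_k)\log\frac{1-\sigma}{1-\sigma_k}.$$

The function $G_k$ is concave and $G_k(\sigma_k)=G_k'(\sigma_k)=0$. Hence $|h_k|\le e^{-k^2}$. On $E_k$ both $|\zeta_1|^2$ and $|\zeta_2|^2$ are close to $1/2$, and

$$dh_k/h_k=p_k\,d\zeta_1/\zeta_1+q_k\,d\zeta_2/\zeta_2 .$$

This gives (i).

On $E_k$ we also have

$$G_k''=-4+O(1/k),\qquad \sigma-\sigma_k=(1/y-k)\big(k^{-2}+O(k^{-3})\big).$$

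Therefore

$$\log|h_k|=-2k^3(1/y-k)^2+O(k^2)\quad\text{on }E_k .$$

On $J_k$ it follows that $\log|h_k|\ge-\frac18k^3+O(k^2)$, while $\log|h_{k\pm1}|\le-\frac98k^3+O(k^2)$. This gives (ii), and Lemma 5.1 applies. ∎

**Proof of Lemma 4.1.** We work on the cylinder $t\in\mathbb R/2\pi\mathbb Z$, $y\in\mathbb R$. Let $\Phi(y)=3^{-1/y}\cos(\pi/y)$ for $y>0$ and $\Phi(y)=0$ for $y\le0$; this function is smooth. Put

$$L=\partial_y+i\Phi'\partial_t,\qquad T=\partial_t,\qquad\lambda_k=(-1)^kk^33^k,$$

$$h_k=\exp\big(\lambda_k(it+\Phi)-10k^3\big).$$

Then $Lh_k=0$ and $Th_k=i\lambda_kh_k$. On $E_k$ we have $|\lambda_k\Phi|\le9k^3$, and (i) follows.

On $J_k$,

$$(-1)^k\Phi\ge3^{-k-1/4}\cos(\pi/4)\ge\tfrac12\,3^{-k}.$$

So $\lambda_k\Phi\ge k^3/2$ and $\lambda_{k\pm1}\Phi\le0$ there. Hence $\log|h_{k\pm1}/h_k|\le-k^3/2+O(k^2)$ on $J_k$, which gives (ii).

Let $U$ and $\beta$ be as in Lemma 5.1, and take $v=U$ and $c=\beta-i\Phi'$. ∎

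With these two proofs, Theorems 1.1 and 1.2 are established.

## 7. Open questions

The construction depends on the light directions forming a circle, so that a pole is a single point and imposes a single equation. In higher dimensions the poles form a hypersurface in the complex quadric, and the corresponding system is overdetermined.

**QUESTION 7.1** *Is the answer to Question 1.1 positive on $\mathbb R^{1+n}$ for $n\ge3$?*

For $r=0$, the right side of (4.3) has unwanted poles at both $\mu=0$ and $\mu=\infty$, and (4.1) removes only one of them.

**QUESTION 7.2** *Is $I_g$ injective on $C_c^\infty(\mathbb R^3)$ for every smooth metric $g$ that equals $g_0$ outside $D$ and is sufficiently close to $g_0$?*
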